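\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[authoryear]{natbib}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\cN{\mathcal N}
\def\cM{\mathcal M}
\def\cJ{\mathcal J}
\def\sn{\mathsf n}
\def\sm{\mathsf m}
\def\HS{\mathrm{HS}}
\def\tp{\intercal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{High-dimensional limits of eigenvalue distributions\\ for non-normal matrix diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider matrix-valued It\^o processes with bounded, adapted and uniformly elliptic coefficients. No continuity, Markov property or invariance is assumed. We prove a dimension-free Wegner estimate for their singular values, valid at every positive time, on all scales and for every initial value, and we extend it to noncommutative polynomials in several such processes. It follows that whenever the $*$-moments of the processes converge, the eigenvalue distribution of every polynomial converges almost surely to the Brown measure of the limit. As applications, we obtain the limiting eigenvalue distributions of non-symmetric generalized Wishart processes, of arbitrary polynomials in interacting generalized Wishart processes, and of arbitrary polynomials in Brownian motions on the real and complex general linear groups.
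\end{abstract}

\section{Introduction}\label{sec:intro}

A basic question about a matrix-valued stochastic differential equation (SDE) is how its eigenvalues are distributed when the dimension is large. The model case is the generalized Wishart process of \citet{GM13},
\begin{equation}\label{eq:gw}
dX_t=g(X_t)\,dB_t\,h(X_t)+h(X_t)\,dB_t^\tp\,g(X_t)+b(X_t)\,dt .
\end{equation}
Throughout, the entries of an $N\times N$ Brownian matrix $B_t$ are independent and have variance $t/N$. Equation \eqref{eq:gw} contains the processes of \citet{Dyson62} and \citet{Bru91}. Its solution is symmetric, and the eigenvalues satisfy a closed system of SDEs. That system underlies the limit theorems of \citet{SYY20} and \citet{MP22} and the fluctuation results of \citet{SYY19}.

The closed system is lost when one removes the symmetrization in \eqref{eq:gw},
\begin{equation}\label{eq:nsgw}
dZ_t=g(Z_t)\,dB_t\,h(Z_t)+b(Z_t)\,dt ,
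\end{equation}
or forms a non-normal polynomial in several solutions of \eqref{eq:gw}. Already for a Brownian matrix the eigenvalues are coupled to the eigenvector overlaps; see \citet{EKY23}. There is nevertheless a natural candidate for the limit of the empirical measure
\[
L_N(A)=\frac1N\sum_{i=1}^N\delta_{\lambda_i(A)} .
\]
A tuple of matrices converges \emph{in $*$-distribution} to a tuple $x$ in a tracial von Neumann algebra if the normalized trace of every polynomial in the matrices and their adjoints converges to the corresponding trace for $x$. The \emph{Brown measure} of an operator $x$ \citep{Brown86} is the probability measure $\mu_x$ on $\C$ with
\[
\int\log|w-z|\,\mu_x(dw)=\tr\log|x-z|,\qquad z\in\C .
\]
Convergence in $*$-distribution does not imply $L_N(A)\to\mu_x$. For example, the nilpotent shift has spectrum $\{0\}$, while the Brown measure of its limit is uniform on the unit circle. What is missing is a bound on the number of small singular values of $A-z$, that is, a \emph{Wegner estimate}.

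Such bounds are known for special processes. \citet{Sniady02} treated a complex Brownian matrix with arbitrary initial value by comparing SDEs for singular values. \citet{BCKP25} proved the conjecture of \citet{Biane97} on Brownian motions on $\mathrm{GL}(N,\C)$, which solve linear equations, by approximating a short increment by a Gaussian matrix. For polynomials in independent Ginibre matrices, convergence was proved by \citet{CGH22} in degree two and by \citet{Han26a} in every degree. \citet{CKMYZ26} obtained it for all polynomials in GUE matrices, and \citet{Han26b} for Wigner and i.i.d.\ matrices whose entries have bounded densities. All these arguments use independent entries, either in the matrices themselves or in an approximation of their increments. For the limiting operators, H\"older bounds on spectral distributions are known under finite free Fisher information \citep{BM20}.

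In this paper we show that ellipticity of the noise is enough. Let $X^N$ be any tuple of $N\times N$ It\^o processes that stays bounded in norm, has bounded drift, and has a covariance comparable to that of Brownian matrices. The coefficients may be arbitrary measurable functions of the past. Our main result (Theorem \ref{thm:limit}) says that for every $t>0$ and every noncommutative polynomial $Q$, almost surely,
\begin{equation}\label{eq:main}
X^N_t\to x\ \text{ in $*$-distribution}\quad\Longrightarrow\quad L_N\big(Q(X^N_t)\big)\to\mu_{Q(x)}\ \text{ weakly}.
\end{equation}
The key estimate concerns a single elliptic matrix process $Y$:
\begin{equation}\label{eq:key}
\frac1N\,\E\,\#\{i:\sigma_i(Y_t)\le\eta\}\le C\,(\eta/\sqrt t)^{\alpha}\qquad\text{for all }\eta>0\text{ and all }N .
\end{equation}
For fixed $N$, a bound of this form belongs to the theory of \citet{KS80}, whose constants depend on the dimension of the state space. In \eqref{eq:key} nothing depends on $N$, and $\alpha$ depends only on the ratio of the ellipticity constants.

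The paper is organized as follows.

Section \ref{sec:main} contains the general results. In Section \ref{sec:wegner} we prove \eqref{eq:key}. A suitably smoothed counting function satisfies a differential inequality of Burgers type, and we apply a maximum principle to its distribution. In Section \ref{sec:gap} we show that the singular values of a rectangular process stay away from zero. The proof is a continuous-time form of the barrier method of \citet{BSS12}. Section \ref{sec:poly} combines the two results to treat polynomials. There we use the reduction to irreducible linear pencils \citep{KV17}. The use of this reduction for least singular values, and the idea of gaining from the extra dimensions generated by a non-invariant subspace, are due to \citet{Han26a}. We deduce \eqref{eq:main} in Section \ref{sec:limit}.

Section \ref{sec:app} is devoted to applications. After establishing convergence in $*$-distribution for Lipschitz equations in Section \ref{sec:star}, we treat systems of the equations \eqref{eq:gw} and \eqref{eq:nsgw} in Section \ref{sec:wishart}, and Brownian motions on $\mathrm{GL}(N,\R)$ and $\mathrm{GL}(N,\C)$ in Section \ref{sec:gl}.

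Auxiliary lemmas are collected in Section \ref{sec:lemmas}.

\section{Wegner estimates and the limit theorem}\label{sec:main}

We write $\|\cdot\|$ for the operator norm and $\langle R,S\rangle=\Tr R^*S$, with norm $\|\cdot\|_\HS$. For tuples, $\|\cdot\|$ is the maximum and $\langle\cdot,\cdot\rangle$ is the sum over the components. A $P\times N$ matrix $Y$ with $P\ge N$ has singular values $\sigma_1\ge\dots\ge\sigma_N$, and we put
\[
\cN(Y,\eta)=\#\{i\le N:\sigma_i(Y)\le\eta\}.
\]
Divided differences are denoted by $f[x,y]=(f(x)-f(y))/(x-y)$, with $f[x,x]=f'(x)$.

A \emph{matrix It\^o process} is a process of complex matrices, or of tuples of them, of the form
\begin{equation}\label{eq:ito}
dY_t=\frac1{\sqrt N}\sum_aS_a(t)\,dW_a(t)+D_t\,dt,\qquad t\in[0,T].
\end{equation}
Here $N$ is the number of columns, the $W_a$ are finitely many independent standard real Brownian motions, $S_a$ and $D$ are progressively measurable, and $Y_0$ is arbitrary. The \emph{covariance form} of $Y$ is
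\[
\Gamma_t(R)=\sum_a|\langle R,S_a(t)\rangle|^2 .
\]
A real or complex Brownian matrix has $\Gamma_t(R)=\|R\|_\HS^2$. We fix constants $0<\lambda\le\Lambda$ and $K,r>0$. Conditions on the coefficients are understood to hold for almost every $(t,\omega)$.

\subsection{Wegner estimate for matrix It\^o processes}\label{sec:wegner}

Let $Y$ be a $P\times N$ matrix It\^o process with $P\ge N$. We use two conditions.
\begin{itemize}
\item[(U)] $\Gamma_t(R)\le\Lambda\|R\|_\HS^2$ for all $R$, and $\|D_t\|\le K$.
\item[(E)] For every $\eta\in(0,r]$ we have $\sum_{u,v}\Gamma_t(uv^*)\ge\lambda\,\cN(Y_t,\eta)^2$. Here $u$ and $v$ run over orthonormal bases of the spectral subspaces for $[0,\eta^2]$ of $Y_tY_t^*$ and $Y_t^*Y_t$, respectively.
\end{itemize}
The sum in (E) does not depend on the bases. Condition (E) holds, in particular, if $\Gamma_t(uv^*)\ge\lambda$ for all unit vectors $u,v$.

\begin{theorem}\label{thm:wegner}
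Assume (U) and (E), and let $\alpha=\lambda/(6000\Lambda)$. There is a constant $C=C(\lambda,\Lambda,K,r,T)$ such that for all $t\in(0,T]$, $\eta>0$ and $k\ge0$,
\begin{align}
\E\,\cN(Y_t,\eta)&\le CN(\eta/\sqrt t)^\alpha,\label{eq:w1}\\
\PP\Big(\cN(Y_t,\eta)\ge CN(\eta/\sqrt t)^\alpha+Ck\Big)&\le e^{-k}.\label{eq:w2}
\end{align}
\end{theorem}

\begin{proof}
\emph{Step 1: a closed differential inequality.} Let $\varphi(x)=(1+x^2)^{-1/2}$ and $\psi(x)=-x\varphi'(x)=x^2\varphi(x)^3$. With $x_i=\sigma_i(Y_t)/\eta$, put
\[
\sn=\sn(t,\eta)=\sum_{i=1}^N\varphi(x_i),\qquad \sm=\eta\,\partial_\eta\sn=\sum_{i=1}^N\psi(x_i).
\]
The slow decay of $\varphi$ gives the product bound
\begin{equation}\label{eq:prod}
|\varphi'[x,y]|\le3\varphi(x)\varphi(y),\qquad x,y\in\R .
\end{equation}
Indeed, suppose $|y|\le|x|$. Then $-\varphi'[x,y]=\varphi(x)^3+y\,(\varphi^3)[x,y]$. Since $1/\varphi$ is $1$-Lipschitz, $|(\varphi^3)[x,y]|\le3\varphi(x)\varphi(y)^3$. Now \eqref{eq:prod} follows from $|y|\varphi(y)^2\le1/2$.

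We also have $\varphi''\le-1/4$ on $[-1/2,1/2]$, and $\varphi\le5\psi$ outside this interval. Let $I=\{i:x_i\le1/2\}$ and $\sn_1=\sum_{i\notin I}\varphi(x_i)$. Then
\[
\sn_1\le5\sm,\qquad |I|^2\ge(\sn-\sn_1)^2\ge\sn^2-2\sn\sn_1 .
\]

Let $\eta\le r$ and apply Lemma \ref{lem:ito} with $f=\varphi(\cdot/\eta)$. Consider the two double sums in \eqref{eq:drift}, without their common factor $(2N\eta^2)^{-1}$. By (E), the terms with $i,j\in I$ and those with $l>N$, $j\in I$ together contribute at most $-\lambda|I|^2/4$. The other terms with $l>N$ are nonpositive. By \eqref{eq:prod}, the remaining terms contribute at most $6\Lambda\sn\sn_1$. Moreover $|\varphi'|\le\varphi$, and $\varphi'(x_i)^2=\psi(x_i)\varphi(x_i)^3\le\psi(x_i)\min(1,\sn^2)$. Hence $d\sn=\beta\,dt+dM$, where
\begin{equation}\label{eq:burgers}
\beta\le\frac{-\lambda\sn^2/4+33\Lambda\sn\sm}{2N\eta^2}+\frac{K\sn}\eta,\qquad
\frac{d\langle M\rangle}{dt}\le\frac{\Lambda\sm\min(1,\sn^2)}{N\eta^2}.
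\end{equation}

\emph{Step 2: a barrier for the distribution of $\sn$.} Fix $p\ge4$, put $q=p/2$, and define
\[
\Psi(u)=p\int_0^uw^{p-1}(1-w)_+^2\,dw,\qquad u\ge0 .
\]
This function is $C^2$, nondecreasing, and constant on $[1,\infty)$, with $\Psi(1)\ge p^{-2}$. It satisfies
\begin{gather*}
\Psi(u)\le\min(u,1)^p,\qquad u\Psi'(u)\le pu^p,\qquad u\Psi''(u)\le p\Psi'(u),\\
\Psi(u)\ge u^p/4\quad\text{for }u\le1/2 .
\end{gather*}
Fix $A>\max\{1,(\sqrt T/r)^\alpha,256(K\sqrt T+1)/\lambda\}$. With $\rho=\eta/\sqrt t$, set
\[
F(t,\eta,\xi)=\E\,\Psi\big(\sn(t,\eta)/\xi\big),\qquad b(t,\eta)=AN\rho^\alpha+p-4 .
\]
We claim that
\begin{equation}\label{eq:claim}
F\le(b/\xi)^q\qquad\text{for all }t\in(0,T]\text{ and }\eta,\xi>0 .
\end{equation}

Suppose that this fails. Then, for some $\varepsilon>0$, the continuous function $F\cdot(\xi/b)^q$ exceeds $1$ somewhere in $\{\eta\ge\varepsilon\}$. Since $F\le\min(1,N/\xi)^{2q}$, every point where the function is at least $1$ satisfies $b\le\xi\le N^2/b$. At such a point $A\rho^\alpha\le1$, so that $\rho\le1$ and $\eta\le r$. Within $\{\eta\ge\varepsilon\}$ these points therefore form a compact set, and the function attains its maximum at some $(t,\eta,\xi)$.

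Write $F$ for $F(t,\eta,\xi)$ at this point, and $u=\sn/\xi$. We may vary $\xi$ freely, increase $\eta$, and decrease $t$. Maximality thus gives
\begin{gather}
\E[u\Psi'(u)]=qF,\qquad F(t,\eta,\xi/4)\le4^qF,\qquad \E[\Psi'(u)\sm]\le\alpha q\xi F,\label{eq:touch}\\
\liminf_{s\uparrow t}\frac{F-F(s,\eta,\xi)}{t-s}\ge-\frac{qF}t .\label{eq:toucht}
\end{gather}
For $u\le1/8$ we have $u\Psi'(u)\le4p\,4^{-p}\Psi(4u)$. By the second relation in \eqref{eq:touch},
\[
\E[u\Psi'(u);\,u\le1/8]\le4p\,2^{-p}F\le qF/2 .
\]
Together with the first relation, this yields
\begin{equation}\label{eq:gain}
\E[u^2\Psi'(u)]\ge qF/16 .
\end{equation}

Now keep $(\eta,\xi)$ fixed and apply It\^o's formula to $\Psi(u)$. Where $\Psi'(u)\ne0$ we have $\sn\le\xi$. Since $\xi\ge b\ge p-4$, it follows that $p\min(1,\sn)\le4\xi+p-4\le5\xi$ there. Using \eqref{eq:burgers} and $u\Psi''\le p\Psi'$, we see that the drift of $\Psi(u)$ is at most
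\[
H=\frac1{N\eta^2}\Big(-\frac\lambda8\,\xi u^2\Psi'(u)+19\Lambda\Psi'(u)\sm\Big)+\frac K\eta\,u\Psi'(u).
\]
This is a bounded continuous function of $Y_t$, so its expectation is continuous in time. The martingale part has bounded quadratic variation. Hence \eqref{eq:touch}--\eqref{eq:gain} give
\[
-\frac{qF}t\le\E H\le qF\Big(\frac\xi{N\eta^2}\Big(-\frac\lambda{128}+19\Lambda\alpha\Big)+\frac K\eta\Big)
\le qF\Big(-\frac{\lambda\xi}{256N\eta^2}+\frac K\eta\Big).
\]
As $F>0$, $\xi\ge AN\rho^\alpha$ and $\rho\le1$, we obtain
\[
\frac{\lambda A}{256}\,\rho^\alpha\le K\eta+\rho^2\le(K\sqrt T+1)\rho^\alpha .
\]
This contradicts the choice of $A$ and proves \eqref{eq:claim}.

\emph{Step 3: conclusion.} By \eqref{eq:claim}, $\PP(\sn\ge\xi)\le p^2(b/\xi)^{p/2}$. Taking $p=4$ and integrating in $\xi$ gives $\E\sn\le8AN\rho^\alpha$. Taking $p=k+4$ and $\xi=e^4b$ bounds the probability by $e^{-k}$. Both assertions follow, because $\cN(Y_t,\eta)\le\sqrt2\,\sn$.
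\end{proof}

\begin{remark}\label{rem:stop}
If (U) and (E) hold only before a stopping time $\tau$, then \eqref{eq:w1} and \eqref{eq:w2} hold on the event $\{\tau>t\}$. To see this, continue $Y$ after $\tau$ with zero drift and independent Brownian increments of covariance form $\lambda\|R\|_\HS^2$.
\end{remark}

\subsection{Spectral gap for rectangular processes}\label{sec:gap}

When $P-N$ is of order $N$, the kernel of $Y^*$ pushes the singular values away from zero. The appropriate hypothesis is the following.
\begin{itemize}
\item[(G)] For every unit vector $v$ with $|Y_tv|\le r$ and every orthonormal family $u_1,\dots,u_{P-N}$ in $\C^P$, we have $\sum_l\Gamma_t(u_lv^*)\ge\lambda N$.
\end{itemize}
Taking the $u_l$ in $\ker Y_t^*$ shows that (G) implies (E).

\begin{theorem}\label{thm:gap}
Assume that (U) and (G) hold before a stopping time $\tau$, and let $t_0\in(0,T]$. There are $\varepsilon,c,C>0$, depending only on $(\lambda,\Lambda,K,r,t_0,T)$, such that
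\[
\PP\big(\sigma_N(Y_t)\le\varepsilon\text{ for some }t\in[t_0,T]\text{ with }t<\tau\big)\le Ce^{-c\sqrt N}.
\]
\end{theorem}

\begin{proof}
We may assume that $N$ is large. Put
\[
\gamma=\Big(\frac\lambda{60\Lambda}\Big)^4,\qquad\gamma'=\frac{e^{-48}\gamma}3,\qquad\delta=\frac{24\varepsilon^2}\lambda,
\]
and take $\varepsilon$ so small that $3\varepsilon\le r$, $24K\varepsilon\le\lambda$ and $\delta\le t_0/2$. By a union bound, it suffices to treat $t\in[t_1+\delta,t_1+2\delta]$ for a fixed $t_1\ge t_0/2$. We work on $\{\tau>t_1\}$.

Let the barrier $a(t)$ increase linearly from $0$ to $2\varepsilon$ on $[t_1,t_1+\delta]$ and then stay constant. Define
\[
h(x)=\sqrt{x^2+\varepsilon^2},\qquad s_i=h(\sigma_i(Y_t))-a(t),\qquad\Phi_t=\frac1N\sum_{i=1}^Ns_i^{-4}.
\]
For any $\kappa>0$ we have $\varepsilon^4\Phi_{t_1}\le\cN(Y_{t_1},\kappa\varepsilon)/N+\kappa^{-4}$. Choose $\kappa$ large and then $\varepsilon$ small. By \eqref{eq:w2} with $k=\sqrt N$ and Remark \ref{rem:stop}, we have $\Phi_{t_1}\le\gamma'\varepsilon^{-4}$ outside an event of probability $e^{-\sqrt N}$.

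Stop at $\tau\wedge(t_1+2\delta)\wedge T$, or earlier if $\Phi$ reaches $\gamma\varepsilon^{-4}$. Until then the $s_i$ are positive and bounded away from zero. We may thus apply Lemma \ref{lem:ito} to $f=\chi(h-a)$, where $\chi(s)=s^{-4}$ is modified smoothly below the range of the $s_i$.

On that range $\chi$ is convex and decreasing, while $h$ is even, convex and $1$-Lipschitz. Therefore
\begin{align*}
f'[\sigma_i,\pm\sigma_j]&=\chi'[s_i,s_j]\,h[\sigma_i,\pm\sigma_j]\,h'(\sigma_i)+\chi'(s_j)\,h'[\sigma_i,\pm\sigma_j]\\
&\le\chi'[s_i,s_j]\le10\big(s_i^{-1}s_j^{-5}+s_i^{-5}s_j^{-1}\big).
\end{align*}
Also $N^{-1}\sum_is_i^{-1}\le\Phi^{1/4}$ and $f'[\sigma_j,0]=-4s_j^{-5}/h(\sigma_j)$. By (G), the drift of $\Phi$ is at most
\[
\frac1N\sum_{j=1}^Ns_j^{-5}\Big(4a'+4K+10\Lambda\Phi^{1/4}-\frac{2\lambda}{3\varepsilon}\,\mathbf 1_{\{h(\sigma_j)\le3\varepsilon\}}\Big).
\]
By the choice of constants, $4a'+4K+10\Lambda\Phi^{1/4}\le2\lambda/(3\varepsilon)$. So the terms with $h(\sigma_j)\le3\varepsilon$ are nonpositive. For the other terms $s_j>\varepsilon$. Consequently
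\[
d\Phi\le\frac\lambda{\varepsilon^2}\,\Phi\,dt+dM,\qquad
\frac{d\langle M\rangle}{dt}\le\frac{16\Lambda}{N^3}\sum_js_j^{-10}\le\frac{16\Lambda\Phi^{5/2}}{\sqrt N}\le\frac C{\sqrt N},
\]
with $M_{t_1}=0$.

By the exponential martingale inequality, $\sup M\le\gamma'\varepsilon^{-4}$ outside an event of probability $e^{-c\sqrt N}$. Gronwall's lemma then gives $\Phi\le2e^{48}\gamma'\varepsilon^{-4}<\gamma\varepsilon^{-4}$. Thus $\Phi$ never reaches the stopping level, and $s_N$ stays positive. For $t\ge t_1+\delta$ this means $h(\sigma_N)>2\varepsilon$, and hence $\sigma_N>\varepsilon$.
\end{proof}

\subsection{Wegner estimate for polynomials}\label{sec:poly}

Let $\cM=\cM_1\times\dots\times\cM_d$, where each $\cM_k$ is the space of all, of all symmetric, or of all antisymmetric complex $N\times N$ matrices. Let $X=(X_1,\dots,X_d)$ be a process \eqref{eq:ito} whose initial value and coefficients lie in $\cM$. Our ellipticity condition is the following.
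\begin{itemize}
\item[(A)] Before a stopping time $\tau$ we have $\|X_t\|\le K$, $\|D_t\|\le K$, and
\[
\lambda\|R\|_\HS^2\le\Gamma_t(R)\le\Lambda\|R\|_\HS^2\qquad\text{for all }R\in\cM .
\]
\end{itemize}
For real symmetric, Hermitian or real matrices, the last requirement is the usual uniform ellipticity on the corresponding real vector space. Adjoints and transposes can be included among the variables, as in Section \ref{sec:wishart}.

\begin{theorem}\label{thm:poly}
Assume (A). Let $Q$ be a polynomial in $d$ noncommuting variables, $z\ne Q(0)$, and $t\in(0,T]$. There are $\alpha,c,C>0$, depending only on $(Q,z,t,d,\lambda,\Lambda,K)$, such that for all $N$ and all $\eta>0$,
\begin{align}
\E\big[\cN(Q(X_t)-z,\eta);\,\tau>t\big]&\le CN\eta^\alpha+Ce^{-c\sqrt N},\label{eq:p1}\\
\PP\big(\cN(Q(X_t)-z,\eta)\ge CN\eta^\alpha+C\sqrt N,\ \tau>t\big)&\le Ce^{-c\sqrt N}.\label{eq:p2}
\end{align}
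\end{theorem}

\begin{proof}
Call an event \emph{negligible} if its intersection with $\{\tau>t\}$ has probability at most $Ce^{-c\sqrt N}$.

\emph{Step 1: reductions.} Splitting a matrix into its symmetric and antisymmetric parts is an orthogonal decomposition and preserves (A). So we may assume that $\cM_k=\{R:R^\tp=\theta_kR\}$ with $\theta_k=\pm1$. By Lemma \ref{lem:lin}, it suffices to prove the two bounds with $Q(X)-z$ replaced by
\[
L=I-\sum_{k=1}^dA_k\otimes X_k ,
\]
where the $n\times n$ matrices $A_k$ are not all zero and have no common invariant subspace other than $0$ and $\C^n$. The sum of their ranges is invariant, so $\sum_kA_kA_k^*$ is invertible. We may assume $N\ge2n^2$.

The process $L$ and its compressions satisfy (U) with constants independent of $N$. When the number of columns is $jN$ with $j\le n$, the normalization in \eqref{eq:ito} only multiplies the covariance form by $j$.

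Identify $u,v\in\C^n\otimes\C^N$ with $n\times N$ matrices $U,V$. Then $(A\otimes I)v$ corresponds to $AV$, and
\[
u^*(A_k\otimes X_k)v=\sum_{i,j}(R_k)_{ij}(X_k)_{ij},\qquad R_k=U^*A_kV .
\]
Projecting onto $\cM$ and using (A), we find that the covariance form of $L$ satisfies $\Gamma^L(uv^*)\ge\frac\lambda4\sum_k\|R_k+\theta_kR_k^\tp\|_\HS^2$.

Write $\overline U=JV+U_0$, where $J$ is $n\times n$ and $U_0V^*=0$. Matrices of the forms $V^\tp(\cdot)V$, $U_0^\tp(\cdot)V$ and $V^\tp(\cdot)U_0$ are mutually orthogonal. Hence
\begin{equation}\label{eq:act}
\Gamma^L(uv^*)\ge\frac\lambda4\sum_k\Big(\big\|V^\tp(J^\tp A_k+\theta_kA_k^\tp J)V\big\|_\HS^2+2\big\|U_0^\tp A_kV\big\|_\HS^2\Big).
\end{equation}

\emph{Step 2: approximate kernel vectors have full rank.} For $0\le j\le n-1$ let $t_j=jt/n$. Given $\varepsilon_j>0$, define the stopping time
\[
\tau_j=\tau\wedge\inf\big\{s\ge t_j:\ |L_sv|\le\varepsilon_j\text{ and }\sigma_{j+1}(V)\le\varepsilon_j\text{ for some unit }v\big\}.
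\]
We show by induction that $\varepsilon_j$ can be chosen independent of $N$ so that $\{\tau_j\le t\}$ is negligible. For $j=0$, any $\varepsilon_0<n^{-1/2}$ works.

Let $j\ge1$. Fix a subspace $E\subset\C^n$ of dimension $j$, with orthogonal projection $\Pi_E$, and put $E'=\sum_kA_kE$. For $s\in[t_{j-1},\tau_{j-1})$, every unit $v\in E\otimes\C^N$ with $|L_sv|\le\varepsilon_{j-1}$ satisfies
\begin{equation}\label{eq:full}
VV^*\ge\varepsilon_{j-1}^2\Pi_E .
\end{equation}
We claim that there is $\varepsilon_E>0$ such that, outside a negligible event,
\begin{equation}\label{eq:gapE}
|L_sv|\ge\varepsilon_E|v|\qquad\text{for all }v\in E\otimes\C^N,\ s\in[t_j,t].
\end{equation}

Suppose first that $E\not\subset E'$, and let $\Pi$ be the projection onto the orthogonal complement of $E'$. On $E\otimes\C^N$ we have $(\Pi\otimes I)L_s=\Pi\otimes I$. Thus \eqref{eq:full} implies $|L_sv|^2\ge\varepsilon_{j-1}^2\Tr(\Pi\Pi_E)>0$, and \eqref{eq:gapE} follows.

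Suppose next that $E\subset E'$. Since $E$ is not invariant, $\dim E'>j$. The restriction $L_s:E\otimes\C^N\to E'\otimes\C^N$ is therefore a rectangular It\^o process with at least $N$ more rows than columns. We check (G) for it.

Let $v$ satisfy \eqref{eq:full}. The vectors $u\in E'\otimes\C^N$ with $UV^\tp=0$ form a subspace of codimension at most $n^2$. For these we may take $J=0$ and $U_0=\overline U$ in \eqref{eq:act}. Since $\sum_kA_k\Pi_EA_k^*$ is positive definite on $E'$,
\[
\Gamma^L(uv^*)\ge\frac\lambda2\sum_k\Tr(U^*A_kVV^*A_k^*U)\ge c|u|^2 .
\]
The span of $N$ or more orthonormal vectors meets this subspace in dimension at least $N-n^2\ge N/2$. So (G) holds on $[t_{j-1},\tau_{j-1})$ with $r=\varepsilon_{j-1}$. Theorem \ref{thm:gap}, started at time $t_{j-1}$, gives \eqref{eq:gapE}.

Because $\|L_s\|\le C$, the bound \eqref{eq:gapE} for $E$ implies the same bound with $\varepsilon_E/2$ for all subspaces in a neighborhood of $E$ that does not depend on $N$. Finitely many such neighborhoods cover the Grassmannian. Hence there is $\varepsilon'>0$ such that, outside a negligible event, $|L_sv|\ge\varepsilon'|v|$ whenever $s\in[t_j,t]$ and $V$ has rank at most $j$. A unit vector with $\sigma_{j+1}(V)\le\varepsilon_j$ lies within $\sqrt n\,\varepsilon_j$ of such a vector. For small $\varepsilon_j$ it therefore satisfies $|L_sv|>\varepsilon_j$, which completes the induction.

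\emph{Step 3: verification of (E).} The right side of \eqref{eq:act} can still vanish if $L$ has a hidden antisymmetry. Consider the space
\[
\cJ=\{J:\ J^\tp=-J,\ JA_k=\theta_kA_k^\tp J\text{ for all }k\}.
\]
The kernel of any $J\in\cJ$ is invariant under the $A_k$, so every nonzero element of $\cJ$ is invertible. Two linearly independent complex matrices have a nonzero singular combination, so $\dim\cJ\le1$. Let $J_0$ span $\cJ$ if $\dim\cJ=1$, and let $J_0=I$ otherwise. Put $Y=(J_0\otimes I)L$.

If $\dim\cJ=1$, then $n$ is even and $Y^\tp=-Y$. All singular values of $Y$ then have even multiplicity \citep{Youla61}. So in both cases
\begin{equation}\label{eq:even}
\cN(Y,\eta)-\dim\cJ\ge\cN(Y,\eta)/2\qquad\text{whenever }\cN(Y,\eta)>0 .
\end{equation}

Fix a time in $[t_{n-1},\tau_{n-1})$ and a small $r>0$. Let $u',v$ be unit vectors with $|Y^*u'|\le r$ and $|Yv|\le r$. Put $u=(J_0^*\otimes I)u'$ and $\gamma=\Gamma^Y(u'v^*)=\Gamma^L(uv^*)$. For small $r$, Step 2 gives $\sigma_n(V)\ge\varepsilon_{n-1}$. Thus $\|J\|\le C$ in the decomposition $\overline U=JV+U_0$, and \eqref{eq:act} gives
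\begin{equation}\label{eq:small}
\|U_0\|_\HS^2+\sum_k\|J^\tp A_k+\theta_kA_k^\tp J\|_\HS^2\le C\gamma .
\end{equation}
Now apply to $v$ the identity
\[
L^\tp(J\otimes I)+(J^\tp\otimes I)L=(J+J^\tp)\otimes I-\sum_k(J^\tp A_k+\theta_kA_k^\tp J)\otimes X_k .
\]
We have $|Lv|\le Cr$, $|L^\tp\bar u|=|Y^*u'|\le r$ and $|\bar u-(J\otimes I)v|=\|U_0\|_\HS$. With \eqref{eq:small} and $\sigma_n(V)\ge\varepsilon_{n-1}$, this yields $\|J+J^\tp\|\le C(r+\sqrt\gamma)$.

The fixed linear map $J\mapsto\big(J+J^\tp,(J^\tp A_k+\theta_kA_k^\tp J)_k\big)$ has kernel $\cJ$. So $J$ lies within $C(r+\sqrt\gamma)$ of $\cJ$, and $\bar u$ lies within $C(r+\sqrt\gamma)$ of $(\cJ\otimes I)v$. In other words, there is a subspace $F_v$ of dimension at most $\dim\cJ$, independent of $u'$, such that
\[
\operatorname{dist}(u',F_v)^2\le C\big(r^2+\Gamma^Y(u'v^*)\big).
\]
Let $\eta\le r$ and sum over an orthonormal basis of vectors $u'$ as in (E). By \eqref{eq:even}, the left side sums to at least $\cN(Y,\eta)/2$. For small $r$ we get $\sum_{u'}\Gamma^Y(u'v^*)\ge c\,\cN(Y,\eta)$. Summing over $v$ proves (E).

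Finally, apply Theorem \ref{thm:wegner} and Remark \ref{rem:stop} to $Y$, started at time $t_{n-1}$, with $k=\sqrt N$. Since $\cN(L,\eta)\le\cN(Y,\|J_0\|\eta)$ and $\{\tau_{n-1}\le t\}$ is negligible, both bounds follow.
\end{proof}

\subsection{Convergence to the Brown measure}\label{sec:limit}

We can now state and prove \eqref{eq:main}.

\begin{theorem}\label{thm:limit}
For each $N$ let $X^N$ be a $d$-tuple satisfying (A), with stopping time $\tau_N$ and constants independent of $N$. Let $t\in(0,T]$, and suppose that almost surely $\tau_N>t$ for all large $N$. Let $Q$ be any noncommutative polynomial. Then, almost surely, along every subsequence on which $X^N_t$ converges in $*$-distribution to some tuple $x$,
\[
L_N\big(Q(X^N_t)\big)\longrightarrow\mu_{Q(x)}\qquad\text{weakly}.
\]
In particular, almost sure convergence in $*$-distribution implies almost sure convergence of the eigenvalue distribution to the Brown measure.
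\end{theorem}

\begin{proof}
Fix $z\ne Q(0)$. Let $\sigma_i$ and $\cN(\eta)$ refer to $Q(X^N_t)-z$, and put $\eta_N=N^{-3/\alpha}$. Apply \eqref{eq:p1} at $\eta_N$, and \eqref{eq:p2} at the $O(\log N)$ dyadic scales in $[\eta_N,1]$. By the Borel--Cantelli lemma, almost surely for all large $N$,
\[
\cN(\eta_N)=0,\qquad\cN(\eta)\le CN\eta^\alpha+C\sqrt N\quad\text{for }\eta_N\le\eta\le1 .
\]
Hence, for every $\delta\in(0,1)$,
\begin{align*}
\limsup_{N\to\infty}\frac1N\sum_{\sigma_i\le\delta}|\log\sigma_i|
&=\limsup_{N\to\infty}\frac1N\Big(\cN(\delta)|\log\delta|+\int_{\eta_N}^\delta\cN(\eta)\,\frac{d\eta}\eta\Big)\\
&\le C\delta^\alpha(1+|\log\delta|).
\end{align*}
The $\sigma_i$ are also eventually bounded above. By Fubini's theorem, almost surely these bounds hold for Lebesgue-almost every $z$. Lemma \ref{lem:girko} now applies to every subsequence that converges in $*$-distribution.
\end{proof}

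\begin{remark}
The nilpotent shift shows that neither $t>0$ nor the lower bound in (A) can be dropped. The restriction $z\ne Q(0)$ in Theorem \ref{thm:poly} is also needed, because an antisymmetric matrix of odd size is singular; see \citet{Han26b}. Theorem \ref{thm:limit} concerns each fixed time. We do not prove uniformity in $t$, or a central limit theorem in the non-normal setting.
\end{remark}

\section{Applications}\label{sec:app}

To apply Theorem \ref{thm:limit} to an SDE, we need a norm bound and the limit of the $*$-moments. Section \ref{sec:star} supplies both. Sections \ref{sec:wishart} and \ref{sec:gl} then only have to check (A).

\subsection{Convergence in $*$-distribution}\label{sec:star}

Write $\|x\|_2^2=\tr x^*x$, with the normalized trace. Consider functions of tuples that are defined in every tracial von Neumann algebra. We call such a function \emph{admissible} if on each operator norm ball, uniformly over the algebras, it is Lipschitz for $\|\cdot\|_2$ and is a uniform limit of $*$-polynomials in operator norm. Examples are $*$-polynomials, locally Lipschitz functions of self-adjoint $*$-polynomials, and $x\mapsto|x|$ \citep{AY81}. Sums and products of admissible functions are admissible.

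Consider the system
\begin{equation}\label{eq:sde}
dZ_k=\sum_\ell g_{k\ell}(Z)\,dB_\ell\,h_{k\ell}(Z)+b_k(Z)\,dt,\qquad1\le k\le d .
\end{equation}
The sum is finite. Each $B_\ell$ is a member of a fixed family of independent real Brownian matrices, or the transpose of one. Repetitions are allowed, so complex Brownian matrices $(B+\mathrm iB')/\sqrt2$ and their adjoints are included. We assume the following.
\begin{itemize}
\item[(B)] The coefficients are admissible, and $\|g_{k\ell}(Z)\|\,\|h_{k\ell}(Z)\|+\|b_k(Z)\|\le C(1+\|Z\|)$. The initial values $Z_0^N$ are deterministic, bounded in norm, and converge in $*$-distribution to $z_0$.
\end{itemize}
The \emph{free equation} is obtained from \eqref{eq:sde} by replacing the Brownian matrices by free circular Brownian motions that are free from $z_0$, and transposes by adjoints \citep{BS98}.

The next statement follows from a standard Euler approximation. For Hermitian equations, see also the preprint \emph{Matrix approximation of free stochastic differential equations}, arXiv:2612.18397.

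\begin{proposition}\label{prop:star}
Assume (B). There is $K$ such that almost surely $\sup_{t\le T}\|Z^N_t\|<K$ for all large $N$. The free equation has a unique norm-bounded solution $(z_t)_{t\le T}$, and for each $t$, almost surely, $Z_t^N\to z_t$ in $*$-distribution.
\end{proposition}

\begin{proof}
The coefficients are locally Lipschitz with linear growth, so \eqref{eq:sde} has a unique global solution. Let $Z^\delta$ be the Euler scheme of mesh $\delta\le1$, in which the coefficients are evaluated at the last grid point. By Lemma \ref{lem:norm}, there are $K$ and $C$ independent of $\delta$ with the following property. Almost surely, for large $N$, both $Z$ and $Z^\delta$ have norm less than $K$, and $Z^\delta$ moves by less than $C\sqrt\delta$ in each grid interval. Stop at the first violation of these bounds.

A term $G\,dB\,H$ contributes $\|G\|_2^2\|H\|_2^2\,dt$ to the It\^o correction for $\|\cdot\|_2^2$. Therefore
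\[
d\|Z-Z^\delta\|_2^2\le C\big(\|Z-Z^\delta\|_2^2+\delta\big)\,dt+dM,\qquad\langle M\rangle_T\le CN^{-2}.
\]
Doob's inequality and the lemmas of Borel--Cantelli and Gronwall give
\begin{equation}\label{eq:euler}
\limsup_{N\to\infty}\,\sup_{t\le T}\|Z_t-Z_t^\delta\|_2\le C\sqrt\delta\qquad\text{almost surely}.
\end{equation}

For fixed $\delta$, the tuple $Z_t^\delta$ is a function of $Z_0$ and finitely many Brownian increments. On norm balls this function is a uniform limit of $*$-polynomials. Independent Wigner matrices and bounded deterministic matrices with a limiting $*$-distribution are almost surely asymptotically free \citep[Theorem 5.4.5]{AGZ10}. We apply this to the Hermitian and anti-Hermitian parts of the increments, whose diagonals are negligible. It follows that $Z^\delta_t$ converges almost surely in $*$-distribution to the free Euler scheme $z_t^\delta$, jointly for any two meshes.

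Hence $\|z^\delta_t\|\le K$, and \eqref{eq:euler} gives $\|z^\delta_t-z^{\delta'}_t\|_2\le C(\sqrt\delta+\sqrt{\delta'})$. By the free It\^o isometry, the limit $z_t$ solves the free equation, and Gronwall's lemma gives uniqueness. Finally, $*$-moments are $\|\cdot\|_2$-Lipschitz on norm balls, so \eqref{eq:euler} yields the convergence of $Z^N_t$.
\end{proof}

\subsection{Application to generalized Wishart processes}\label{sec:wishart}

Let $B_1,\dots,B_d$ be independent Brownian matrices, all real or all complex. In the real case we assume that the initial values are real and that the coefficients map real tuples to real matrices. We consider systems in which each equation has one of the forms
\begin{align}
dZ_k&=g_k(Z)\,dB_k\,h_k(Z)+b_k(Z)\,dt,\label{eq:t1}\\
dZ_k&=g_k(Z_k)\,dB_k\,h_k(Z_k)+h_k(Z_k)\,dB_k^*\,g_k(Z_k)+b_k(Z)\,dt.\label{eq:t2}
\end{align}
In \eqref{eq:t1}, the inverses of $g_k(Z)$ and $h_k(Z)$ are assumed to exist and to be bounded on each norm ball, uniformly in $N$. In \eqref{eq:t2}, $Z_k(0)$ and $b_k(Z)$ are self-adjoint, and $g_k,h_k:\R\to\R$ are locally Lipschitz functions without zeros.

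\begin{theorem}\label{thm:wishart}
Suppose that such a system satisfies (B), and let $z_t$ solve its free equation. For every $t>0$ and every noncommutative polynomial $Q$, almost surely,
\[
L_N\big(Q(Z^N_t,Z_t^{N*})\big)\longrightarrow\mu_{Q(z_t,z_t^*)}\qquad\text{weakly}.
\]
In particular, for the non-symmetric generalized Wishart process \eqref{eq:nsgw} we have $L_N(Z^N_t)\to\mu_{z_t}$ almost surely.
\end{theorem}

\begin{proof}
We build a tuple $X$ whose components span all $Z_k$ and $Z_k^*$. The driving matrices are independent, so the covariance form of $X$ is the sum of the contributions of the separate equations. Omitting the index $k$, these are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
equation&components of $X$&factors of $\cM$&covariance form\\\hline
\eqref{eq:t1}, real&$(Z\pm Z^\tp)/2$&symm., antisymm.&$\|g^*(R_1+R_2)h^*\|_\HS^2$\\
\eqref{eq:t1}, complex&$Z,\ Z^*$&all, all&$\|g^*R_1h^*\|_\HS^2+\|hR_2g\|_\HS^2$\\
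\eqref{eq:t2}, real&$Z$&symmetric&$4\|gRh\|_\HS^2$\\
\eqref{eq:t2}, complex&$Z$&all&$\|gRh\|_\HS^2+\|hRg\|_\HS^2$
\end{tabular}
\end{center}
Let $\tau_N$ be the first time at which $\|Z^N\|$ reaches the constant $K$ of Proposition \ref{prop:star}. Before $\tau_N$, the matrices $g_k^{\pm1}$, $h_k^{\pm1}$ and $b_k$ are bounded, so (A) holds. Proposition \ref{prop:star} and Theorem \ref{thm:limit} give the result.
\end{proof}

\begin{remark}
With constant $g_k,h_k$, zero drift, zero initial value and complex noise, Theorem \ref{thm:wishart} reduces to the almost sure weak convergence theorem of \citet{CKMYZ26} for GUE polynomials. In general, no assumption is made on the eigenvalues of $Z_0^N$, and their empirical measures need not converge.
\end{remark}

Theorem \ref{thm:wegner} also gives information on the symmetric equation \eqref{eq:gw} itself, with no continuity of its coefficients.

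\begin{corollary}\label{cor:holder}
Let $g,h,b$ be bounded real Borel functions with $|g|,|h|\ge c_0>0$ on $[x-r,x+r]$. Every solution of \eqref{eq:gw}, with any real symmetric initial value, satisfies
\[
\E\,L_N(X_t)([x-\eta,x+\eta])\le C(\eta/\sqrt t)^\alpha,\qquad\eta>0,\ 0<t\le T .
\]
The constants depend only on $c_0$, $r$, $T$ and the bounds on $g,h,b$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:wegner} to $Y=X-x$. Condition (U) is clear. Let $u_i,u_j$ belong to a real orthonormal eigenbasis of $X_t$, with eigenvalues $\lambda_i,\lambda_j\in[x-r,x+r]$. Then
\[
\Gamma_t(u_iu_j^\tp)\ge g(\lambda_i)^2h(\lambda_j)^2+g(\lambda_j)^2h(\lambda_i)^2\ge2c_0^4,
\]
which gives (E).
\end{proof}

\subsection{Application to Brownian motions on general linear groups}\label{sec:gl}

Let $dG_k=G_k\,dB_k$ for $1\le k\le d$, with $B_k$ as in Section \ref{sec:wishart}. These are independent Brownian motions on $\mathrm{GL}(N,\R)$ or $\mathrm{GL}(N,\C)$. In the real case the initial values are real, and the Stratonovich convention differs only by the scalar factor $e^{t/(2N)}$. The complex case of the next result with $Q=G_1$ is contained in \citet{BCKP25}.

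\begin{theorem}\label{thm:gl}
Suppose that the deterministic initial values converge jointly in $*$-distribution, and that they and their inverses are bounded in norm. Let $z_t$ be the solution of the free equation, a tuple of free multiplicative Brownian motions. For every $t>0$ and every noncommutative polynomial $Q$, almost surely, $L_N(Q(G_t,G_t^*))\to\mu_{Q(z_t,z_t^*)}$ weakly.
\end{theorem}

\begin{proof}
Condition (B) holds. By It\^o's formula,
\[
dG_k^{-1}=-dB_k\,G_k^{-1}+\kappa N^{-1}G_k^{-1}\,dt,
\]
with $\kappa=1$ in the real case and $\kappa=0$ in the complex case. By Lemma \ref{lem:norm}, almost surely for large $N$, all $G_k^{\pm1}$ stay in a fixed open norm ball on $[0,t]$. Until they leave it, the first two rows of the table give (A), with $g=G_k$ and $h=I$. Proposition \ref{prop:star} and Theorem \ref{thm:limit} apply.
\end{proof}

\section{Useful lemmas}\label{sec:lemmas}

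The first lemma is It\^o's formula for singular values, as used in Theorems \ref{thm:wegner} and \ref{thm:gap}. It does not require the singular values to be distinct.

\begin{lemma}\label{lem:ito}
Let $Y$ satisfy (U), and let $f$ be smooth and even. At time $t$ choose orthonormal bases $(u_i)_{i\le P}$ and $(v_j)_{j\le N}$ with $Y_t=\sum_{i\le N}\sigma_iu_iv_i^*$, and put $\Gamma_{ij}=\Gamma_t(u_iv_j^*)$. Then $d\sum_if(\sigma_i)=\beta\,dt+dM$, where $M$ is a local martingale with $d\langle M\rangle/dt\le\Lambda N^{-1}\sum_if'(\sigma_i)^2$, and
\begin{equation}\label{eq:drift}
\beta\le K\sum_i|f'(\sigma_i)|+\frac1{2N}\sum_{i,j\le N}\sum_\pm w_{ij}^\pm\,f'[\sigma_i,\pm\sigma_j]+\frac1{2N}\sum_{l>N}\sum_{j\le N}\Gamma_{lj}\,f'[\sigma_j,0].
\end{equation}
The weights satisfy $w^\pm_{ij}\ge0$ and $w^+_{ij}+w^-_{ij}=(\Gamma_{ij}+\Gamma_{ji})/2\le\Lambda$.
\end{lemma}

\begin{proof}
Let $H(Y)=\left(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\right)$. Up to an additive constant, $F(Y)=\sum_if(\sigma_i)$ equals $\frac12\Tr f(H(Y))$, so it is smooth. The eigenvectors of $H(Y)$ are $(u_i,\pm v_i)/\sqrt2$ with eigenvalues $\pm\sigma_i$, and $(u_l,0)$ for $l>N$ with eigenvalue $0$.

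In an eigenbasis with eigenvalues $x_a$, the second derivative of $\Tr f(H)$ in a Hermitian direction $H'$ is $\sum_{a,b}f'[x_a,x_b]\,|H'_{ab}|^2$. For a direction $S$ with $y_{ij}=u_i^*Sv_j$, this gives
\begin{align*}
DF(S)&=\sum_if'(\sigma_i)\operatorname{Re}y_{ii},\\
D^2F(S,S)&=\frac14\sum_{i,j\le N}\sum_\pm|y_{ij}\pm\bar y_{ji}|^2f'[\sigma_i,\pm\sigma_j]+\sum_{l>N}\sum_{j\le N}|y_{lj}|^2f'[\sigma_j,0].
\end{align*}
Take $S=S_a(t)$, sum over $a$, and apply It\^o's formula. The identity for the weights is the parallelogram law. The bound on $\langle M\rangle$ is (U) with $R=\sum_if'(\sigma_i)u_iv_i^*$.
\end{proof}

The second lemma reduces polynomials to irreducible pencils. It rests on the linearization of \citet{Higman40}; compare \citet[Sections 2 and 3.1]{Han26a}.

\begin{lemma}\label{lem:lin}
Let $z\ne Q(0)$. There are pencils $L_i(X)=I-\sum_kA_{ik}\otimes X_k$, $1\le i\le\ell$, and constants $C,\eta_0>0$, all independent of $N$, with the following properties. For each $i$, either $L_i=I$, or the $A_{ik}$ are not all zero and have no nontrivial common invariant subspace. For $\|X\|\le K$ and $\eta\le\eta_0$,
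\[
\cN(Q(X)-z,\eta)\le\sum_{i=1}^\ell\cN\big(L_i(X),C\eta^{1/\ell}\big).
\]
\end{lemma}

\begin{proof}
The identity
\[
\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}a+bc&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-c&1\end{pmatrix}=\begin{pmatrix}a&b\\-c&1\end{pmatrix}
\]
splits a monomial into two shorter ones. Using it repeatedly, we obtain $(Q-z)\oplus I=E_1LE_2$, where $L$ is affine and $E_1,E_2$ are polynomial matrices with polynomial inverses. Since $z\ne Q(0)$, the matrix $L(0)$ is invertible, and we may assume $L(0)=I$.

A maximal chain of invariant subspaces of the coefficients puts $L$ in block upper triangular form, with diagonal blocks $L_i$ as stated. Such a matrix is a product of the matrices $I\oplus L_i\oplus I$ and of unipotent block triangular matrices. The latter, as well as $E_1$ and $E_2$, have bounded inverses for $\|X\|\le K$.

By the min-max principle, $\cN(S_1S_2,\eta_1\eta_2)\le\cN(S_1,\eta_1)+\cN(S_2,\eta_2)$ for square matrices. Applying this to the factorization proves the lemma.
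\end{proof}

The third lemma provides the norm bounds of Section \ref{sec:app}.

\begin{lemma}\label{lem:norm}
Let $X$ be a $d$-tuple of $N\times N$ It\^o processes with martingale part $M$.
\begin{enumerate}
\item If $\Gamma\le\Lambda\|\cdot\|_\HS^2$ on $[s,s+\delta]$, then $\sup_{s\le u\le s+\delta}\|M_u-M_s\|\le9\sqrt{\Lambda\delta}$ with conditional probability at least $1-de^{-N}$, given the past at time $s$.
\item Let $m_t=1+\sup_{s\le t}\|X_s\|$. If $\Gamma_t\le C_1^2m_t^2\|\cdot\|_\HS^2$ and $\|D_t\|\le C_1m_t$, then $\PP(m_T>Cm_0)\le Ce^{-N}$, where $C=C(C_1,d,T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The unit sphere of $\C^N$ has a $1/4$-net with at most $9^{2N}$ points, and $\|A\|\le2\max\operatorname{Re}u^*Av$, with $u,v$ in the net. Each of the corresponding real martingales has quadratic variation at most $\Lambda\delta/N$. So the first bound fails with probability at most $d\,9^{4N}e^{-81N/8}\le de^{-N}$.

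For the second, choose $\delta$ with $2C_1(9\sqrt\delta+\delta)<1$. On an interval of length $\delta$, apply the first part to the process stopped when $m$ doubles. It shows that $m$ doubles with probability at most $de^{-N}$. There are $\lceil T/\delta\rceil$ such intervals.
\end{proof}

The last lemma is Girko's Hermitization. It is the deterministic case of \citet[Lemma 4.3]{BC12}, since convergence in $*$-distribution of bounded matrices gives weak convergence of the singular value distributions of all their shifts.

\begin{lemma}\label{lem:girko}
Let $A_N$ be $N\times N$ matrices that are bounded in norm and converge in $*$-distribution to $x$, as $N\to\infty$ along some sequence. Suppose that for Lebesgue-almost every $z\in\C$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\sum_{i:\ \sigma_i(A_N-z)\le\delta}|\log\sigma_i(A_N-z)|=0 .
\]
Then $L_N(A_N)\to\mu_x$ weakly.
\end{lemma}

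\end{document}
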